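\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Diag}{Diag}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\W}{\mathbb{W}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{{\bf e}}
\newcommand{\op}{{\rm op}}
\newcommand{\head}[1]{\medskip\noindent\underline{\bf #1}.}

\title{Path Following in Semidefinite Programming:\\ Straight-Line Complexity and Data-Independent Iteration Bounds}
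\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For linear programming, there is an interior-point method that is nearly as fast as the best piecewise linear trajectory near the central path, and whose iteration count is bounded in terms of the dimension alone. We extend both properties to semidefinite programming, up to a doubly logarithmic factor in the accuracy. For $n\times n$ matrices and $m$ constraints, a single method reduces the duality gap by a factor $\varepsilon$ within each of three iteration bounds: $O(\sqrt n\log(1/\varepsilon))$; the least number of segments of a trajectory in a wide neighborhood, times a polynomial in $n$ and $\log\log(1/\varepsilon)$; and $n^{3m+O(1)}\log\log(1/\varepsilon)$. The constants do not depend on the data, and no strict complementarity or nondegeneracy is assumed. No method that moves along straight lines in a wide neighborhood can attain the third bound, even for $n=3$.
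\end{abstract}

\noindent{\bf AMS Class:} 90C22, 90C51, 90C31, 90C60

\section{Introduction}

Semidefinite programming (SDP) is the best understood class of matrix optimization problems, and interior-point methods are the standard way to solve it to high accuracy \cite{NT,deKlerk}. Let $\Sn$ be the space of $n\times n$ symmetric matrices, $n\ge2$. Given $F_0,\ldots,F_m\in\Sn$ and ${\bf c}\in\mathbb{R}^m$, $m\ge1$, we consider the dual pair
\begin{equation}\label{sdp}
\begin{array}{cl}
\displaystyle\operatornamewithlimits{minimize}_{{\bf x}\in\mathbb{R}^m} & {\bf c}^\top{\bf x}\\[4pt]
\mbox{subject to} & X=F_0+\sum_{i=1}^m x_iF_i\succeq0,
\end{array}
\qquad
\begin{array}{cl}
\displaystyle\operatornamewithlimits{maximize}_{S\succeq0} & -\langle F_0,S\rangle\\[4pt]
\mbox{subject to} & \langle F_i,S\rangle=c_i,\ \ i=1,\ldots,m.
\end{array}
\end{equation}
The duality gap of a feasible pair is $\langle X,S\rangle$. The central path consists of the feasible pairs with $X(t)S(t)=e^{-t}I$, $t\in\mathbb{R}$. Following it from $t_0$ to $t_f=t_0+T$ reduces the gap by the factor $\varepsilon=e^{-T}$, and classical methods do this in $O(\sqrt n\,T)$ iterations. Other barriers change the coefficient of $T$ (see \cite{SZ} for a recent example), but the resulting bounds remain linear in $T$.

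For linear programming, much more is known. Vavasis and Ye \cite{VY} obtained an iteration bound that depends only on the constraint matrix, and Monteiro and Tsuchiya \cite{MT} proved such a bound for the curvature integral of the central path. Allamigeon, Dadush, Loho, Natura and V\'egh \cite{ADLNV} then designed a method with two properties. It is {\it nearly optimal on every instance}: up to a polynomial factor, it needs no more iterations than there are segments in the best piecewise linear trajectory in a wide neighborhood of the path. This number of segments is called the straight-line complexity. The method is also {\it data independent}: it stops after $2^nn^{O(1)}$ iterations on every problem with $n$ variables. Exponentially many segments can be necessary \cite{ABGJ}.

To our knowledge, neither property has been established for an interior-point method for SDP. Curvature integrals for SDP are studied in \cite{KOT}. Superlinear rates are classical under strict complementarity \cite{KSS,LSZ}. The ramification of the central path at its limit was bounded by Basu and Mohammad-Nezhad \cite{BM1,BM2}, and ramification was very recently used by Mohammad-Nezhad, Sampourmahani and Terlaky \cite{MST} to obtain superlinear methods. A rate, however, describes the tail of the path of one instance, and does not say when that tail is reached. Bounds of a different nature come from real algebraic geometry. SDP feasibility can be decided in polynomial time for fixed $m$ \cite{PK}, and semialgebraic problems of fixed dimension can be solved with a doubly logarithmic dependence on the accuracy \cite{Renegar}. These algorithms are symbolic, and are exponential in the number of variables even when the central path is simple.

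There are two obstacles to extending the linear theory. First, it rests on a partition of the coordinates into those that stay constant and those that decay. In SDP the partition is replaced by subspaces, which rotate along the path and are never known exactly. Second, the straight-line complexity of SDP has no bound in terms of the dimension: it can grow linearly in $T$ for $n=3$.

In this paper, we construct a predictor-corrector method whose number of iterations is at most
\begin{equation}\label{three}
\min\Big\{\lceil8\sqrt n\,T\rceil,\quad O\Big(n^{3.5}K_\theta\log\frac{n(2+T)}{\theta}\Big),\quad n^{3m+O(1)}\log(2+T)\Big\}.
\end{equation}
Here $K_\theta$ is the straight-line complexity in the wide neighborhood with an arbitrary parameter $\theta\in(0,1]$. The bounds hold for all real data and for the whole run. Thus both properties carry over to SDP at the cost of a factor of order $\log\log(1/\varepsilon)$.

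Our approach has a parallel in the analysis of strong regularity for composite matrix optimization by Cui and Ding \cite{CD}, which builds on \cite{Robinson,Sun}. There the linearized Karush-Kuhn-Tucker (KKT) system is written in an eigenbasis. The rotation of the eigenspaces, which produces the sigma term, acts through a Hadamard multiplier with entries in $[0,1]$. Once this rotation is isolated, an inner product argument yields nonsingularity. We work along the whole path instead of at a solution. The rotation is absorbed into a nonsymmetric matrix $A$, which a multiplier of the same kind keeps bounded. The predictor then follows the cone automorphisms generated by $A$, where $A$ is chosen to leave the KKT subspace as nearly invariant as possible.

Several ideas are borrowed. The Newton direction, and the use of exponential updates with a symmetric generator, appear in Permenter's geodesic method \cite{Permenter}. The splitting of a straight segment into constant and decaying parts follows \cite{ADLNV}. The central path was viewed as a flow on a Grassmannian in \cite{Zhao}, B\'ezout's theorem was applied to its curvature in \cite{DMS}, and a trust-region predictor was used in \cite{LMT}.

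Section \ref{sec:pre} collects facts on the KKT subspace, moving subspaces and algebraic functions. Section \ref{sec:path} defines a curvature of the central path and shows that it is exponentially small away from a controlled number of scales. The method and the bounds \eqref{three} are given in Section \ref{sec:main}. Section \ref{sec:eig} treats the minimization of the largest eigenvalue, and Section \ref{sec:end} concludes.

We write $\|\cdot\|$ for the Euclidean norm of a vector and the Frobenius norm of a matrix or linear operator, and $\|\cdot\|_\op$ for the operator norm. The identity matrix or operator is $I$. A dot denotes the derivative in $t$. All constants hidden in $O(\cdot)$ are absolute.

\section{Preliminaries and background results}\label{sec:pre}

\subsection{The scaled KKT subspace and the Newton direction}

\begin{assumption}\label{ass}
The matrices $F_1,\ldots,F_m$ are linearly independent, and \eqref{sdp} has a feasible pair with $X\succ0$ and $S\succ0$.
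\end{assumption}

This assumption is in force throughout. It implies that the central path exists, is unique and is real analytic \cite[Chapter 3]{deKlerk}. Let $\cL={\rm span}\{F_1,\ldots,F_m\}$, $\mathbb{E}=\mathbb{R}\times\Sn\times\Sn$ and $\e=(1,I,I)\in\mathbb{E}$. The {\it KKT subspace} is
\[
\W:=\{(\tau,X,S)\in\mathbb{E}\mid X-\tau F_0\in\cL,\ \langle F_i,S\rangle=\tau c_i,\ i=1,\ldots,m\}.
\]
Its dimension is $p=n(n+1)/2+1\le n^2$. For an invertible matrix $G$ and $t\in\mathbb{R}$, define
\[
\cT_{G,t}(\tau,X,S):=(\tau,\,G^{-1}XG^{-\top},\,e^tG^\top SG),\qquad \W(G,t):=\cT_{G,t}\W .
\]
Then $\cT_{GH,t+h}=\cT_{H,h}\cT_{G,t}$. For any $A\in\mathbb{R}^{n\times n}$ we have $\cT_{e^{hA},h}=e^{h\cR_A}$, where
\[
\cR_A(\tau,X,S):=(0,\ -AX-XA^\top,\ S+A^\top S+SA).
\]
It follows that
\begin{equation}\label{conj}
\|\cR_A\|_\op\le1+2\|A\|,\quad \cT_{H,0}\cR_A\cT_{H,0}^{-1}=\cR_{H^{-1}AH},\quad
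\|\cT_{H,0}^{\pm1}\|_\op\le\max\{\|H\|_\op^2,\|H^{-1}\|_\op^2\}.
\end{equation}

Let $\cL_G=G^{-1}\cL G^{-\top}$, and let $\Pi_G$ be the orthogonal projector of $\Sn$ onto $\cL_G$. The elements of $\W(G,t)$ with $\tau=0$ form the subspace $\{0\}\times\cL_G\times\cL_G^\perp$. Hence there is a unique $D=D(G,t)\in\Sn$, the {\it Newton direction}, such that $(1,I+D,I-D)\in\W(G,t)$. Indeed, for any ${\bf w}=(1,I+U,I+U')\in\W(G,t)$,
\begin{equation}\label{newton}
D=(I-\Pi_G)U-\Pi_GU',\qquad\mbox{so that}\qquad \delta(G,t):=\|D\|\le\|{\bf w}-\e\|.
\end{equation}
The next lemma expresses the strong regularity of the scaled central path equation, with constants that do not depend on the data. Closely related estimates appear in \cite{Permenter}.

\begin{lemma}\label{lem:newton}
Suppose that $\delta=\delta(G,t)<1$, and let $D=D(G,t)$.

\smallskip\noindent (i) The pair $X=G(I+D)G^\top$, $S=e^{-t}G^{-\top}(I-D)G^{-1}$ is strictly feasible, and $\langle X,S\rangle\le ne^{-t}$.

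\smallskip\noindent (ii) $\delta(G(I+D)^{1/2},t)\le\delta^2$.

\smallskip\noindent (iii) $G^{-1}X(t)G^{-\top}=e^E$ for some $E\in\Sn$ with $\|E\|\le\delta/\sqrt{1-\delta}$.
\end{lemma}
\begin{proof}
Statement (i) follows from the definition of $D$. For (ii), the map $\cT_{(I+D)^{1/2},0}$ sends $(1,I+D,I-D)$ to $(1,I,I-D^2)$, and \eqref{newton} applies.

For (iii), both $(1,e^E,e^{-E})$ and $(1,I+D,I-D)$ lie in $\W(G,t)$. Therefore $\langle e^E-I-D,\,e^{-E}-I+D\rangle=0$. With $Y=\cosh E-I\succeq0$ and $Z=\sinh E$, this says that $\|Z-D\|=\|Y\|$. Since $Z^2=Y^2+2Y$ and $\|Y\|\le\tr Y$, we get
\[
2\tr Y=\|Z\|^2-\|Y\|^2\le(\|Y\|+\delta)^2-\|Y\|^2\le2\delta\tr Y+\delta^2 .
\]
Thus $\|E\|^2\le2\tr Y\le\delta^2/(1-\delta)$.
\end{proof}

\subsection{Variational analysis of moving subspaces}

For a subspace $\V\subseteq\mathbb{E}$ with orthogonal projector $P$ and a linear operator $\cR$, define the {\it defect}
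\[
\dft(\V,\cR):=\|(I-P)\cR P\|.
\]
It vanishes exactly when $\V$ is invariant under $\cR$.

\begin{lemma}\label{lem:defect}
(i) For invertible $\cT$, we have $\dft(\cT\V,\cT\cR\cT^{-1})\le\|\cT\|_\op\|\cT^{-1}\|_\op\dft(\V,\cR)$.

\smallskip\noindent (ii) Let $\cT(t)$ be invertible with $\dot\cT=\cR(t)\cT$, and let $P(t)$ be the projector onto $\cT(t)\V$. Then $\dot P=Q+Q^*$ with $Q=(I-P)\cR P$. In particular, $\|\dot P\|=\sqrt2\,\|Q\|$.
\end{lemma}
\begin{proof}
(i) Let $P'$ be the projector onto $\cT\V$. Then $(I-P')\cT P=0$ and $\cT^{-1}P'=P\cT^{-1}P'$. Hence
\[
(I-P')\cT\cR\cT^{-1}P'=(I-P')\cT\,[(I-P)\cR P]\,\cT^{-1}P'.
\]
(ii) Differentiating $P\cT{\bf v}=\cT{\bf v}$ for ${\bf v}\in\V$ gives $\dot PP=Q$. Differentiating $P^2=P$ gives $\dot P=\dot PP+P\dot P$. Finally, $Q^2=0$.
\end{proof}

\begin{lemma}\label{lem:flow}
Let $\cR$ be self-adjoint with eigenvalues in $\{0,\frac12,1\}$, and let $\dim\V=p$. There is a nonempty set $\cB\subset\mathbb{R}$ of at most $2p+1$ points such that
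\[
\dft(e^{t\cR}\V,\cR)\le(2p)^{3/2}e^{-\dist(t,\cB)/2},\qquad t\in\mathbb{R}.
\]
\end{lemma}
\begin{proof}
Let $B:\mathbb{R}^p\to\mathbb{E}$ be linear with range $\V$. The Cauchy-Binet formula in an eigenbasis of $\cR$ gives
\[
\varphi(t):=\det(B^*e^{2t\cR}B)=\sum_{k=0}^{2p}\gamma_ke^{kt},\qquad\gamma_k\ge0.
\]
Let $P(t)$ be the projector onto $e^{t\cR}\V$. Then $(\log\varphi)'=2\tr(P\cR)$, and Lemma \ref{lem:defect}(ii) yields $(\log\varphi)''=4\dft(e^{t\cR}\V,\cR)^2$. On the other hand, $(\log\varphi)''$ is the variance of $k$ under the weights $\gamma_ke^{kt}/\varphi(t)$.

Let $\cB$ consist of $0$ and the at most $2p$ breakpoints of $t\mapsto\max_k(\log\gamma_k+kt)$. Put $u=\dist(t,\cB)$. One index $k_0$ attains the maximum on all of $[t-u,t+u]$. Comparing the terms at $t\pm u$, we see that every $k\ne k_0$ has weight at most $e^{-u}$ at $t$. So the variance is at most $2p\,(2p)^2e^{-u}$.
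\end{proof}

\subsection{Properties of bounded algebraic functions}

We use Schottky's theorem \cite[Chapter XII]{Conway} in the following form. There is an absolute constant $C_0$ such that every holomorphic function $f$ on the unit disc that omits the values $\pm2$ and has $|f(0)|\le1$ satisfies $|f(z)|\le C_0$ for $|z|\le1/2$.

\begin{lemma}\label{lem:alg}
Let $f:\mathbb{R}\to[-1,1]$ be real analytic. Suppose that $Q(e^{-t},f(t))\equiv0$ for a nonzero complex polynomial $Q(\mu,y)$ of degree at most $d$. Then there is a nonempty set $\cB\subset\mathbb{R}$ of at most $4d^2$ points such that
\[
|\dot f(t)|\le6e^{2\pi}C_0\,e^{-\dist(t,\cB)/d}\qquad\mbox{whenever }\dist(t,\cB)\ge8d.
\]
\end{lemma}
\begin{proof}
By analyticity we may take $Q$ irreducible. It has positive degree $k\le d$ in $y$. The resultant of $Q$ and $\partial_yQ$ with respect to $y$ is a nonzero polynomial in $\mu$ of degree at most $(2d-1)d$. The polynomials $Q(\mu,\pm2)$ are nonzero too, since otherwise $Q$ would be a constant multiple of $y\mp2$. Let $\cB$ consist of $0$ and the numbers $-\log|\mu|$, where $\mu\ne0$ is a root of one of these three polynomials. Then $|\cB|\le4d^2$.

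Fix $t$ with $u=\dist(t,\cB)\ge8d$. For $z$ in the strip $|{\rm Re}\,z-t|<u$, the polynomial $Q(e^{-z},\cdot)$ has $k$ simple roots, none equal to $\pm2$. These roots are holomorphic functions on the strip, and one of them extends $f$. The shift $z\mapsto z+2\pi{\rm i}$ permutes them. Hence $f$ has period $2\pi{\rm i}\rho$ for an integer $1\le\rho\le d$.

Put $u'=u-2\pi d\ge d$. For real $s$ with $|s-t|\le u'$, the open disc of radius $2\pi d$ about $s$ lies in the strip, and $|f(s)|\le1$. Schottky's theorem gives $|f|\le C_0$ on $s+{\rm i}[-\pi d,\pi d]$, which contains a full period. Consequently the Fourier expansion $f(z)=\sum_{j\in\mathbb{Z}}a_je^{j(z-t)/\rho}$ satisfies $|a_j|\le C_0e^{-|j|u'/\rho}$. Therefore
\[
|\dot f(t)|\le2C_0\sum_{j\ge1}je^{-ju'/d}\le6C_0e^{-u'/d}.\qedhere
\]
\end{proof}

\section{Variational analysis of the central path}\label{sec:path}

Call $G$ a {\it central frame} at $t$ if $GG^\top=X(t)$. In that case $\cT_{G,t}(1,X(t),S(t))=\e$, so $\e\in\W(G,t)$.

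\begin{definition}
The {\it orbit curvature} of the central path at $t$ is
\[
\kappa(t):=\min\{\dft(\W(G,t),\cR_A)\mid A\in\mathbb{R}^{n\times n},\ \|A\|\le\sqrt n\},
\]
where $G$ is a central frame at $t$.
\end{definition}

Two central frames differ by an orthogonal factor on the right. By \eqref{conj} and Lemma \ref{lem:defect}(i), $\kappa(t)$ does not depend on the frame. Taking $A=0$ shows that
\begin{equation}\label{trivial}
\kappa(t)\le\sqrt p\le n.
\end{equation}
We shall also use the map $J(\tau,X,S):=(0,X-\tau I,S-\tau I)$. It satisfies $\|J\|_\op\le3\sqrt n$. For a central frame, it sends $\W(G,t)$ into $\{0\}\times\cL_G\times\cL_G^\perp$.

\subsection{The curvature along a straight segment}

For $\theta\in(0,1]$, the {\it wide neighborhood} $\cN(\theta)$ is the set of strictly feasible pairs with $\lambda_{\min}(XS)\ge\theta\langle X,S\rangle/n$. The {\it level} of such a pair is the number $t$ with $\langle X,S\rangle=ne^{-t}$.

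\head{Comparison with the central path} Every $(X,S)\in\cN(\theta)$ of level $t$ satisfies
\begin{equation}\label{wide}
\frac{\theta}{2n}X(t)\preceq X\preceq2n\,X(t).
\end{equation}
To see this, let $(1,\widehat X,\widehat S)=\cT_{G,t}(1,X,S)$ for a central frame $G$. From $\langle\widehat X-I,\widehat S-I\rangle=0$ and $\langle\widehat X,\widehat S\rangle=n$ we get $\tr\widehat X+\tr\widehat S=2n$. Hence $\widehat X,\widehat S\preceq2nI$, and $\widehat X\succeq\theta\widehat S^{-1}\succeq(\theta/2n)I$. Note also that the gap is affine along any segment of feasible pairs, because $\cL\perp\cL^\perp$.

\head{The critical scales of a segment} A straight segment forces the curvature to be small at most of its levels.

\begin{proposition}\label{prop:segment}
Suppose that $\cN(\theta)$ contains a segment whose endpoints have levels $t^0\le t^1$. Then there are a set $\cB$ of $O(n^3)$ points and a number $M=O(n^7\theta^{-2})$ such that
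\[
\kappa(t)\le Me^{-\dist(t,\cB)/2},\qquad t\in[t^0,t^1].
\]
\end{proposition}
\begin{proof}
We put $t^0$ and $t^1$ into $\cB$. By \eqref{trivial}, it then suffices to treat $t\in[t^0+1,t^1-1]$.

Let $X^0$ and $X^1$ be the first components of the endpoints. The point of level $t$ on the segment has first component $X^\lambda=\lambda X^0+(1-\lambda)X^1$, where
\[
\lambda=e^{t^0-t}\,\frac{1-e^{t-t^1}}{1-e^{t^0-t^1}} .
\]
Both $\lambda e^{t-t^0}$ and $1-\lambda$ lie in $[\frac12,1]$. Choose an invertible $K$ and reals $b_i$ with $X^1=KK^\top$ and $e^{t^0}X^0=K\Diag(e^{b_i})K^\top$. Set
\[
K(t):=K\Diag\big(\max\{1,e^{(b_i-t)/2}\}\big).
\]
Then $\frac12K(t)K(t)^\top\preceq X^\lambda\preceq2K(t)K(t)^\top$. By \eqref{wide}, the matrix $H:=K(t)^{-1}X(t)K(t)^{-\top}$ satisfies
\[
\Gamma^{-1}I\preceq H\preceq\Gamma I,\qquad\Gamma:=4n/\theta.
\]

The points $b_i$ divide the line into at most $n+1$ intervals. On each of them $K(t)=K_0e^{t\Lambda}$, where $K_0$ is constant and $\Lambda$ is diagonal with entries in $\{0,-\frac12\}$. So $\W(K(t),t)=e^{t\cR_\Lambda}\W(K_0,0)$ there, and $\cR_\Lambda$ is self-adjoint with eigenvalues in $\{0,\frac12,1\}$. For each interval, add to $\cB$ the points supplied by Lemma \ref{lem:flow}. This gives $|\cB|=O(n^3)$.

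Now $G=K(t)H^{1/2}$ is a central frame. Put $A=H^{-1/2}\Lambda H^{1/2}$. By \eqref{conj} and Lemmas \ref{lem:defect}(i) and \ref{lem:flow},
\begin{equation}\label{rseg}
r:=\dft(\W(G,t),\cR_A)\le\Gamma^2(2p)^{3/2}e^{-\dist(t,\cB)/2}.
\end{equation}

It remains to bound $\|A\|$. Let $V=A+A^\top$, so that $\cR_A\e=(0,-V,I+V)$. Let ${\bf z}$ be the component of this vector orthogonal to $\W(G,t)$. Since $\e\in\W(G,t)$, we have $\|{\bf z}\|\le r\|\e\|\le2\sqrt n\,r$. Write $J{\bf z}=(0,Z_1,Z_2)$, a vector of norm at most $6nr$. Applying $J$ to $\cR_A\e-{\bf z}$ shows that $-V-Z_1\in\cL_G$ and $I+V-Z_2\in\cL_G^\perp$. Hence
\[
V=-\Pi_GI-(I-\Pi_G)Z_1+\Pi_GZ_2,\qquad\|V\|\le\sqrt n+6nr.
\]
Moreover $\|V\|^2=2\|A\|^2+2\tr A^2\ge2\|A\|^2$, because $\tr A^2=\tr\Lambda^2\ge0$.

If $r\le1/(15\sqrt n)$, we obtain $\|A\|\le\sqrt n$, and so $\kappa(t)\le r$. Otherwise \eqref{trivial} gives $\kappa(t)\le15n^{3/2}r$. In both cases the claim follows from \eqref{rseg}.
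\end{proof}

\subsection{The curvature of an arbitrary central path}

In this subsection we use the central frame $G(t)=X(t)^{1/2}$ and write $\Pi(t)=\Pi_{G(t)}$.

\head{The spectral frame} The rotation of the eigenspaces of $X(t)$ can be absorbed by a bounded generator, however close together or far apart the eigenvalues are.

\begin{proposition}\label{prop:frame}
For all $t\in\mathbb{R}$, we have $\kappa(t)\le3\sqrt n\,\|\dot\Pi(t)\|$.
\end{proposition}
\begin{proof}
Put $A=G^{-1}\dot G$ and $V=A+A^\top=G^{-1}\dot XG^{-1}$. Then $\frac{d}{dt}\cT_{G(t),t}=\cR_A\cT_{G(t),t}$. Differentiating $\cT_{G(t),t}(1,X(t),S(t))=\e$ gives
\[
(0,-V,I+V)=\cR_A\e=-\cT_{G,t}(0,\dot X,\dot S)\in\{0\}\times\cL_G\times\cL_G^\perp=:\W_0(t).
\]
Thus $V=-\Pi I$ and $\|V\|\le\sqrt n$. Let $G=U\Diag(s_1,\ldots,s_n)U^\top$ with $U$ orthogonal. The identity $G\dot G+\dot GG=GVG$ yields
\begin{equation}\label{hadamard}
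U^\top AU=\Omega\circ(U^\top VU),\qquad\Omega_{ij}=\frac{s_j}{s_i+s_j}\in[0,1].
\end{equation}
Hence $\|A\|\le\sqrt n$, and $A$ is admissible in the definition of $\kappa(t)$.

Let $P$ and $P_0$ be the projectors onto $\W(G,t)$ and $\W_0(t)$. Every ${\bf w}\in\W(G,t)$ is a multiple of $\e$ plus $J{\bf w}\in\W_0(t)$. Since $\cR_A\e\in\W_0(t)\subseteq\W(G,t)$, we get
\[
(I-P)\cR_AP=(I-P)\,[(I-P_0)\cR_AP_0]\,JP.
\]
Finally, $\W_0(t)$ is the image of a fixed subspace under $\cT_{G(t),t}$, and $P_0=0\oplus\Pi\oplus(I-\Pi)$. By Lemma \ref{lem:defect}(ii), the bracket has norm $\|\dot P_0\|/\sqrt2=\|\dot\Pi\|$.
\end{proof}

\head{The algebraic degree} Since $G(t)$ involves $n$ square roots, we do not estimate the degree of $\Pi$ directly. We split its entries into bounded terms that involve four eigenvalues each.

\begin{proposition}\label{prop:degree}
Let $Y,Z\in\Sn$ have norm one. Then $\langle Y,\Pi(t)Z\rangle$ is a sum of at most $n^4$ real analytic functions $f:\mathbb{R}\to[-1,1]$. Each of them satisfies $Q(e^{-t},f(t))\equiv0$ for a nonzero polynomial $Q$ of degree $O(n^{m+7})$.
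\end{proposition}
\begin{proof}
By Rellich's theorem \cite[Section II.6]{Kato}, $X(t)=\sum_as_a(t)^2E_a(t)$. Here the at most $n$ functions $s_a>0$ are real analytic and pairwise distinct outside a discrete set. The $E_a$ are real analytic, mutually orthogonal projectors of constant rank $k_a$, with sum $I$.

Regard $\Pi$ as the orthogonal projector of $\mathbb{R}^{n\times n}$ onto $\cL_G$. Then $\langle Y,\Pi Z\rangle$ is the sum, over all $a_1,\ldots,a_4$, of the functions
\[
f:=\langle E_{a_1}YE_{a_2},\,\Pi(E_{a_3}ZE_{a_4})\rangle\in[-1,1].
\]
The matrices $G^{-1}F_iG^{-1}$ form a basis of $\cL_G$, with Gram matrix $N_{ij}=\tr(X^{-1}F_iX^{-1}F_j)$. Therefore
\[
f=\frac{1}{s_{a_1}s_{a_2}s_{a_3}s_{a_4}}\sum_{i,j=1}^m(N^{-1})_{ij}\,\langle F_i,E_{a_1}YE_{a_2}\rangle\,\langle F_j,E_{a_3}ZE_{a_4}\rangle .
\]
Let $\chi(z)=\det(zI-X)$, and fix an open interval of $t$ on which the $s_a$ are distinct. There $\chi^{(k_a)}(s_a^2)\ne0$. Expanding $\adj(zI-X)=\chi(z)(zI-X)^{-1}$ at $z=s_a^2$ gives
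\[
E_a=k_a\,\frac{\partial_z^{k_a-1}\adj(zI-X)}{\chi^{(k_a)}(z)}\bigg|_{z=s_a^2}.
\]
By Cramer's rule, $f=g_1/g_2$ on this interval. Here $g_1$ and $g_2$ are polynomials of degree $O(mn)$ in $({\bf x},s_{a_1},\ldots,s_{a_4})$, and $g_2$ does not vanish along the path.

With $X=F_0+\sum_ix_iF_i$, consider the following system in the unknowns $(\mu,{\bf x},\sigma_1,\ldots,\sigma_4,y)\in\mathbb{C}^{m+6}$:
\[
\left\{\begin{array}{ll}
\mu\langle F_i,\adj X\rangle-c_i\det X=0, & i=1,\ldots,m,\\[3pt]
\chi^{(k_{a_l}-1)}(\sigma_l^2)=0, & l=1,\ldots,4,\\[3pt]
y\,g_2({\bf x},\sigma)-g_1({\bf x},\sigma)=0.
\end{array}\right.
\]
It is solved by the arc $(e^{-t},{\bf x}(t),s_{a_1}(t),\ldots,s_{a_4}(t),f(t))$. Along this arc, the Jacobian with respect to $({\bf x},\sigma,y)$ is block triangular. Its diagonal blocks are $-\mu(\det X)N$, the numbers $2\sigma_l\chi^{(k_{a_l})}(\sigma_l^2)$, and $g_2$. All are nonsingular. So a subarc lies on an irreducible component of the solution set of dimension one.

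B\'ezout's inequality \cite{Heintz} states that the degrees of the irreducible components sum to at most the product of the degrees of the equations. This product is $n^m(2n)^4O(mn)=O(n^{m+7})$, as $m\le n^2$. The closure of the projection of our component to the $(\mu,y)$-plane is a curve of no larger degree. Its equation $Q$ satisfies $Q(e^{-t},f(t))=0$ on an interval, and hence on $\mathbb{R}$.
\end{proof}

\head{The critical scales of the whole path} Combining the last two propositions gives a description of the path that is uniform in the data.

\begin{theorem}\label{thm:path}
There are numbers $d=O(n^{m+7})$ and $M=O(n^7)$, depending only on $n$ and $m$, with the following property. For every problem \eqref{sdp} satisfying Assumption \ref{ass}, there is a nonempty set $\cB\subset\mathbb{R}$ of at most $4n^8d^2$ points such that
\[
\kappa(t)\le Me^{-\dist(t,\cB)/d},\qquad t\in\mathbb{R}.
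\]
In particular, $\int_{-\infty}^{\infty}\sqrt{\kappa(t)}\,dt\le n^{3m+O(1)}$.
\end{theorem}
\begin{proof}
Let $Y$ and $Z$ range over an orthonormal basis of $\Sn$. Proposition \ref{prop:degree} produces at most $n^8$ functions $f$, with a common degree bound $d$. Let $\cB$ be the union of the sets that Lemma \ref{lem:alg} assigns to them, and put $u=\dist(t,\cB)$.

If $u\ge8d$, then $\|\dot\Pi(t)\|=O(n^6e^{-u/d})$, and Proposition \ref{prop:frame} gives the claim. If $u<8d$, it follows from \eqref{trivial}. The integral is at most $4d|\cB|\sqrt M$.
\end{proof}

\section{The method and its iteration bounds}\label{sec:main}

As usual in path following, we assume that a point near the central path is given. The input is $(G_0,t_0)$ with $\delta(G_0,t_0)\le1/4$, and a target $t_f=t_0+T$ with $T>0$.

\medskip\noindent{\bf Algorithm 1.} For $k=0,1,\ldots$, and while $t_k<t_f$, do the following.

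\smallskip\noindent{\it Step 1 (generator).} Let $A_k$ minimize $\dft(\W(G_k,t_k),\cR_A)$ over $\|A\|\le2\sqrt n$, and let $r_k$ be the minimum value. Set
\[
h=\frac{1}{10\sqrt n}\log\frac{1}{10\sqrt n\,r_k}\qquad(h=+\infty\mbox{ if }r_k=0).
\]
If $h<1/(8\sqrt n)$, replace $(A_k,h)$ by $(0,1/(8\sqrt n))$. Put $h_k=\min\{h,t_f-t_k\}$.

\smallskip\noindent{\it Step 2 (predictor).} Set $\widetilde G=G_ke^{h_kA_k}$ and $t_{k+1}=t_k+h_k$.

\smallskip\noindent{\it Step 3 (corrector).} Compute $D=D(\widetilde G,t_{k+1})$ and set $G_{k+1}=\widetilde G(I+D)^{1/2}$. Let $(X_{k+1},S_{k+1})$ be the pair that Lemma \ref{lem:newton}(i) associates with $(\widetilde G,t_{k+1})$.

\medskip
Since $\cR_A$ is affine in $A$, Step 1 is a linear least squares problem over a ball, with $n^2$ unknowns. Solving it within a constant factor of the minimum would only change the constants below. An iteration also requires one Newton system, one matrix exponential and one matrix square root. We work in exact real arithmetic and count iterations.

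\begin{lemma}\label{lem:step}
Algorithm 1 is well defined, and $\delta(G_k,t_k)\le1/4$ for all $k$. Every iteration except possibly the last satisfies
\begin{equation}\label{step}
h_k\ge\max\Big\{\frac1{8\sqrt n},\ \frac1{10\sqrt n}\log\frac1{20\sqrt n\,\kappa(t_k)}\Big\}.
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $\delta(G_k,t_k)\le1/4$, and drop the index $k$. Let $D=D(G,t)$ and ${\bf w}_0=(1,I+D,I-D)$. By Lemma \ref{lem:newton}(ii), the induction step amounts to showing that $\delta(\widetilde G,t+h)\le1/2$.

First let $A=0$ and $h\le1/(8\sqrt n)$. Then $(1,I+D,e^h(I-D))\in\W(G,t+h)$. By \eqref{newton}, the new Newton direction is $(I-\Pi_G)D+e^h\Pi_GD-(e^h-1)\Pi_GI$. Its norm is at most $e^h(1/4+h\sqrt n)<1/2$.

Otherwise $re^{10\sqrt n\,h}\le1/(10\sqrt n)$. Let $P$ be the projector onto $\W(G,t)$ and $\cR=\cR_A$. Then $\|\cR\|_\op\le5\sqrt n$ and $\|{\bf w}_0\|\le2\sqrt n$. The vector $e^{-sP\cR P}{\bf w}_0$ stays in $\W(G,t)$ for all $s$. Hence
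\[
{\bf w}:=e^{h\cR}e^{-hP\cR P}{\bf w}_0\in\W(\widetilde G,t+h),\qquad
{\bf w}-{\bf w}_0=\int_0^he^{s\cR}\,(I-P)\cR P\,e^{-sP\cR P}{\bf w}_0\,ds.
\]
It follows that $\|{\bf w}-{\bf w}_0\|\le re^{10\sqrt n\,h}/5\le\eta:=1/(50\sqrt n)$. The first coordinate $\tau$ of ${\bf w}$ satisfies $|\tau-1|\le\eta$. By \eqref{newton},
\[
\delta(\widetilde G,t+h)\le\|{\bf w}/\tau-\e\|\le\|{\bf w}_0-\e\|+\frac{\eta(1+\|{\bf w}_0\|)}{1-\eta}\le\frac{\sqrt2}4+\frac3{49}<\frac12.
\]

To prove \eqref{step}, it suffices to show that $r\le2\kappa(t)$. By Lemma \ref{lem:newton}(iii), $G=G_cH$, where $G_c$ is a central frame and $H=e^{-E/2}$ with $\|E\|<0.3$. Let $A_c$ attain $\kappa(t)$ in the frame $G_c$. Then $\|H^{-1}A_cH\|\le e^{0.3}\sqrt n$, so $H^{-1}A_cH$ is feasible in Step 1. By \eqref{conj} and Lemma \ref{lem:defect}(i), its defect is at most $e^{0.6}\kappa(t)\le2\kappa(t)$.
\end{proof}

The next lemma turns a curvature profile into an iteration count.

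\begin{lemma}\label{lem:count}
Suppose that $\kappa(t)\le Me^{-\dist(t,\cB)/d}$ on $[t_0,t_f]$, where $M,d\ge1$ and $\cB$ is finite and nonempty. Then Algorithm 1 stops after $O\big(|\cB|\,d\sqrt n\,\log(nM(2+T))\big)$ iterations.
\end{lemma}
\begin{proof}
We may add $t_0$ to $\cB$, so that $u_k:=\dist(t_k,\cB)\le T$. Put $L=\log(20\sqrt n\,M)$ and ignore the last iteration.

The iterates with $u_k<2dL$ lie in $|\cB|$ intervals of length $4dL$. Since $h_k\ge1/(8\sqrt n)$, there are $O(|\cB|\,d\sqrt n\,L)$ of them.

If $u_k\ge2dL$, then \eqref{step} gives $h_k\ge u_k/(20d\sqrt n)$. For $v\ge2dL$, the iterates with $v\le u_k<2v$ lie in $2|\cB|$ intervals of length $v$. Each interval contains at most $20d\sqrt n+1$ of them. Summing over the $O(\log(2+T))$ values $v=2^{j+1}dL\le T$, $j\ge0$, completes the proof.
\end{proof}

\begin{definition}
The {\it straight-line complexity} $K_\theta$ is the least number of line segments contained in $\cN(\theta)$ such that every $t\in[t_0,t_f]$ is the level of a point on one of them.
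\end{definition}

Any method that passes from level $t_0$ to level $t_f$ along straight segments in $\cN(\theta)$ takes at least $K_\theta$ steps. This holds for every choice of search directions and step lengths, even with full knowledge of the path. We can now state the main result.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, Algorithm 1 generates strictly feasible pairs and stops with a duality gap of at most $ne^{-t_f}$. The number of iterations is at most each of the following:

\smallskip\noindent (i) $\lceil8\sqrt n\,T\rceil$;

\smallskip\noindent (ii) $O\big(n^{3.5}K_\theta\log(n(2+T)/\theta)\big)$, for every $\theta\in(0,1]$;

\smallskip\noindent (iii) $n^{3m+O(1)}\log(2+T)$.
\end{theorem}
\begin{proof}
Feasibility, the bound on the gap and (i) follow from Lemmas \ref{lem:newton}(i) and \ref{lem:step}.

For (ii), apply Proposition \ref{prop:segment} to each of the $K_\theta$ segments, and let $\cB$ be the union of the resulting sets. Enlarging $\cB$ can only decrease $\dist(t,\cB)$. So Lemma \ref{lem:count} applies with $|\cB|=O(n^3K_\theta)$, $d=2$ and $M=O(n^7\theta^{-2})$.

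For (iii), combine Theorem \ref{thm:path} with Lemma \ref{lem:count}. The count is $O(n^{8.5}d^3\log(n(2+T)))$ with $d=O(n^{m+7})$.
\end{proof}

The algorithm uses no knowledge of $\theta$, of the sets $\cB$, or of any algebraic degree. The next result shows that (iii) is out of reach for straight-line methods, even on strictly complementary problems. It is based on the square-root behavior studied by Monteiro and Wright \cite{MW} for degenerate complementarity problems.

\begin{proposition}\label{prop:lower}
For $\eta\ge0$, consider the problem with $n=3$ and $m=2$ of minimizing $x_2+\eta x_1$ subject to
\[
X=\begin{bmatrix}1&x_1&0\\x_1&x_2&0\\0&0&x_1\end{bmatrix}\succeq0.
\]
It is strictly complementary when $\eta>0$. If $e^{-t_f}\ge\eta^2$, then $K_\theta\ge T/(4\log(144/\theta))$, whereas Algorithm 1 takes $O(\log(2+T))$ iterations.
\end{proposition}
\begin{proof}
The pair $X=\Diag(1,0,0)$, $S=\Diag(0,1,\eta)$ is optimal, which gives the first claim. With $\mu=e^{-t}$, the central path is $x_2=x_1^2+\mu$, $x_1=2\mu/(\eta+\sqrt{\eta^2+8\mu})$. For $\mu\ge\eta^2$ we have $\sqrt\mu/2\le x_1\le\sqrt\mu$. By \eqref{wide}, a point of $\cN(\theta)$ with gap $3\mu\ge3\eta^2$ satisfies
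\[
\theta\sqrt\mu/12\le X_{33}\le6\sqrt\mu .
\]
Take a segment in $\cN(\theta)$ whose endpoints have gaps $3\mu'$ and $3\mu''$, where $\eta^2\le\mu'<\mu''$. At its point with $\mu=\sqrt{\mu'\mu''}$, the weight of the second endpoint is at most $\mu/\mu''$. Hence
\[
\theta(\mu'\mu'')^{1/4}/12\le X_{33}\le6\big(\sqrt{\mu'}+\mu/\sqrt{\mu''}\big)=12\sqrt{\mu'} .
\]
Thus $\mu''/\mu'\le(144/\theta)^4$, which proves the lower bound. The upper bound is Theorem \ref{thm:main}(iii).
\end{proof}

\begin{remark}
The factor $\log(2+T)$, which is absent for linear programming, has an arithmetic cause. Consider minimizing $x$ subject to $\left[\begin{smallmatrix}1&x\\x&2\end{smallmatrix}\right]\succeq0$. Its solution $(X^*,S^*)$ is strictly complementary, with $x=-\sqrt2$. On the segment from this solution to a fixed central point, with parameter $\lambda\in(0,1]$, the two matrices dominate fixed multiples of $X^*+\lambda I$ and $S^*+\lambda I$. So $K_\theta=1$ for a fixed $\theta>0$ and all $T$.

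On the other hand, $k$ rational operations on fixed rational inputs produce denominators of at most $2^{2^{O(k)}}$, and $|\sqrt2-a/b|\ge1/(4b^2)$ for integers $a$ and $b\ge1$. Thus a method with a bounded number of rational operations per iteration needs $\Omega(\log T)$ iterations here. This argument does not cover methods that use irrational primitives, as Algorithm 1 does.
\end{remark}

\section{Applications to problems involving the largest eigenvalue}\label{sec:eig}

We now consider the composite matrix problem
\begin{equation}\label{eig}
\operatornamewithlimits{minimize}_{{\bf x}\in\mathbb{R}^k}\quad\lambda_1\Big(C+\sum_{i=1}^kx_iB_i\Big),
\end{equation}
where $\lambda_1$ is the largest eigenvalue and $B_1,\ldots,B_k\in\Sn$ are linearly independent with trace zero. The Lov\'asz theta number is of this form. After a shift we may assume that $\tr C=0$, and we exclude the trivial case $C=0$. The strong regularity of solutions to such problems is characterized in \cite{CD}. The bounds below hold whether or not that property is present.

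\head{The semidefinite formulation} Problem \eqref{eig} amounts to minimizing $\zeta$ subject to $X=\zeta I-C-\sum_ix_iB_i\succeq0$. This is \eqref{sdp} with $m=k+1$. The matrix $S=I/n$ is dual feasible, so Assumption \ref{ass} holds.

\head{The starting point} Put $\zeta_0=4\|C\|$, $G_0=\sqrt{\zeta_0}\,I$ and $e^{-t_0}=\zeta_0/n$. Then
\[
\cT_{G_0,t_0}(1,\ \zeta_0I-C,\ I/n)=(1,\ I-C/\zeta_0,\ I).
\]
By \eqref{newton}, $\delta(G_0,t_0)\le1/4$.

\begin{corollary}
Let $0<\varepsilon\le1/4$ and $T=\log(4/\varepsilon)$. From this starting point, Algorithm 1 finds a point whose objective value in \eqref{eig} is within $\varepsilon\|C\|$ of the optimum, together with a dual certificate. It takes at most
\[
\min\big\{O(\sqrt n\log(1/\varepsilon)),\ \ n^{3k+O(1)}\log\log(1/\varepsilon)\big\}
\]
iterations, for all $C,B_1,\ldots,B_k$. The bound of Theorem \ref{thm:main}(ii) holds as well.
\end{corollary}
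\begin{proof}
The final gap is at most $ne^{-t_f}=\varepsilon\|C\|$, and feasibility gives $\lambda_1(C+\sum_ix_iB_i)\le\zeta$. Now apply Theorem \ref{thm:main}.
\end{proof}

\section{Conclusion}\label{sec:end}

We have extended the instance-wise and data-independent guarantees of interior-point methods from linear to semidefinite programming, up to a doubly logarithmic factor in the accuracy. Once the rotation of the eigenspaces is absorbed into the generator of the predictor, the remaining curvature is concentrated near finitely many scales. Their number is controlled by the straight-line complexity and also by the algebraic degree of the path.

The factor $n^{3m+O(1)}$ is polynomial only for fixed $m$, so our results do not give a polynomial algorithm for exact semidefinite programming. We do not know the best possible factor. We have also not studied rounding errors, or how to reduce the cost of Step 1 to that of a Newton system.

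\begin{thebibliography}{99}\small
\bibitem{ABGJ} X. Allamigeon, P. Benchimol, S. Gaubert and M. Joswig, Log-barrier interior point methods are not strongly polynomial, SIAM J. Appl. Algebra Geom. 2 (2018).
\bibitem{ADLNV} X. Allamigeon, D. Dadush, G. Loho, B. Natura and L. A. V\'egh, Interior point methods are not worse than simplex, Proc. 63rd IEEE FOCS (2022).
\bibitem{BM1} S. Basu and A. Mohammad-Nezhad, On the central path of semidefinite optimization: degree and worst-case convergence rate, arXiv:2105.06630.
\bibitem{BM2} S. Basu and A. Mohammad-Nezhad, On the complexity of analyticity in semi-definite optimization, arXiv:2301.06257.
\bibitem{Conway} J. B. Conway, Functions of One Complex Variable I, 2nd ed., Springer, 1978.
\bibitem{CD} Y. Cui and C. Ding, Nonsmooth composite matrix optimization: strong regularity, constraint nondegeneracy and beyond, arXiv preprint, July 2019.
\bibitem{DMS} J.-P. Dedieu, G. Malajovich and M. Shub, On the curvature of the central path of linear programming theory, Found. Comput. Math. 5 (2005).
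\bibitem{Heintz} J. Heintz, Definability and fast quantifier elimination in algebraically closed fields, Theoret. Comput. Sci. 24 (1983).
\bibitem{KOT} S. Kakihara, A. Ohara and T. Tsuchiya, Curvature integrals and iteration complexities in SDP and symmetric cone programs, Comput. Optim. Appl. 57 (2014).
\bibitem{Kato} T. Kato, Perturbation Theory for Linear Operators, 2nd ed., Springer, 1976.
\bibitem{deKlerk} E. de Klerk, Aspects of Semidefinite Programming, Kluwer, 2002.
\bibitem{KSS} M. Kojima, M. Shida and S. Shindoh, Local convergence of predictor-corrector infeasible-interior-point algorithms for SDPs and SDLCPs, Math. Program. 80 (1998).
\bibitem{LMT} G. Lan, R. D. C. Monteiro and T. Tsuchiya, A polynomial predictor-corrector trust-region algorithm for linear programming, SIAM J. Optim. 19 (2009).
\bibitem{LSZ} Z.-Q. Luo, J. F. Sturm and S. Zhang, Superlinear convergence of a symmetric primal-dual path following algorithm for semidefinite programming, SIAM J. Optim. 8 (1998).
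\bibitem{MST} A. Mohammad-Nezhad, P. Sampourmahani and T. Terlaky, Ramification of weighted central paths and super-linear interior-point methods for semi-definite optimization, arXiv:2611.07080.
\bibitem{MT} R. D. C. Monteiro and T. Tsuchiya, A strong bound on the integral of the central path curvature and its relationship with the iteration-complexity of primal-dual path-following LP algorithms, Math. Program. 115 (2008).
\bibitem{MW} R. D. C. Monteiro and S. J. Wright, Local convergence of interior-point algorithms for degenerate monotone LCP, Comput. Optim. Appl. 3 (1994).
\bibitem{NT} Yu. Nesterov and M. J. Todd, Primal-dual interior-point methods for self-scaled cones, SIAM J. Optim. 8 (1998).
\bibitem{Permenter} F. Permenter, A geodesic interior-point method for linear optimization over symmetric cones, arXiv:2008.08047.
\bibitem{PK} L. Porkolab and L. Khachiyan, On the complexity of semidefinite programs, J. Global Optim. 10 (1997).
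\bibitem{Renegar} J. Renegar, On the computational complexity of approximating solutions for real algebraic formulae, SIAM J. Comput. 21 (1992).
\bibitem{Robinson} S. M. Robinson, Strongly regular generalized equations, Math. Oper. Res. 5 (1980).
\bibitem{SZ} Z. Song and R. Zhang, A matrix Lee-Sidford barrier and faster semidefinite programming, arXiv:2611.30757.
\bibitem{Sun} D. Sun, The strong second-order sufficient condition and constraint nondegeneracy in nonlinear semidefinite programming and their implications, Math. Oper. Res. 31 (2006).
\bibitem{VY} S. A. Vavasis and Y. Ye, A primal-dual interior point method whose running time depends only on the constraint matrix, Math. Program. 74 (1996).
\bibitem{Zhao} G. Zhao, Representing the space of linear programs as the Grassmann manifold, Math. Program. 121 (2010).
\end{thebibliography}

\end{document}
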